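# Uniqueness and non-uniqueness of non-commutative $p$-adic $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd. We prove that $SK_1$ of the total ring of fractions of the Iwasawa algebra of $H\rtimes\mathbb Z_p$ vanishes for every finite group $H$. This is the uniqueness statement in the main conjecture of equivariant Iwasawa theory of Ritter and Weiss. We also prove that the analogous statement fails in higher dimension. For the false Tate group, the Heisenberg group and all open subgroups of $GL_2(\mathbb Z_p)$, the values of an element of the localised $K_1$-group do not even determine its boundary. This disproves the integrality conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob.

## 1. Introduction

Throughout, $p$ is an odd prime and $K/\mathbb Q_p$ is a finite extension with ring of integers $\mathcal O$. We put $\Lambda(G)=\mathcal O[[G]]$, write $\operatorname{nr}$ for reduced norms, and set $[x,y]=xyx^{-1}y^{-1}$.

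Schneider and Venjakob [SV] studied $SK_1(\Lambda(G))$ in order to understand whether a non-commutative $p$-adic $L$-function is determined by its values. They proved that this group vanishes for principal congruence subgroups of split reductive groups when $p\ge5$, and found a uniform group of dimension $9$ for which it does not. A $p$-adic $L$-function, however, lies in $K_1$ of a *localisation* of $\Lambda(G)$. We treat the uniqueness question there.

### Dimension one

Let $G=H\rtimes\mathbb Z_p$ with $H$ finite, and let $\mathcal Q(G)$ be the total ring of fractions of $\Lambda(G)$. It is semisimple, and $SK_1(\mathcal Q(G))$ is the kernel of $\operatorname{nr}$ on $K_1(\mathcal Q(G))$.

The main conjecture of Ritter and Weiss [RW1] asserts that a *unique* element of $K_1(\mathcal Q(G))$ interpolates the $p$-adic Artin $L$-functions, and that it has a prescribed boundary. Existence was proved, assuming $\mu=0$, by Ritter–Weiss [RW2] and Kakde [Ka]. Uniqueness amounts to $SK_1(\mathcal Q(G))=0$. The following was known.

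* The vanishing holds if $G=H\times\mathbb Z_p$, if $p\nmid |H|$, or if $G$ is pro-$p$ with an abelian subgroup of index $p$ (see [La]). By Wang's theorem it holds whenever the Schur indices are square-free.
* Lau [La] reduced the problem to pro-$p$ groups with unramified coefficients. Forrás [Fo] described the Wedderburn components in general.
* Ritter and Weiss [RW3] reduced it to explicit cyclic division algebras and began an induction along the unit filtration of an order. They left open the levels "of type $t\geq2$" and the passage from the order to the division algebra.
* The vanishing would follow from Suslin's conjecture on fields of cohomological dimension $3$. The case of two-dimensional local fields is proved in [Ma], but the centres occurring here are not such fields.

**Theorem A.** *For every finite group $H$ and every $G=H\rtimes\mathbb Z_p$,*
$$SK_1(\mathcal Q(G))=0.$$
*More precisely, $\Lambda(G)[1/p]$ is a finite product of Azumaya algebras $\mathcal A$ over rings $C\cong\mathcal O_L[[T]][1/p]$, with $L/K$ finite. If $F=\operatorname{Frac}C$, the reduced norm induces isomorphisms*
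$$K_1(\mathcal A)\cong C^\times,\qquad K_1(\mathcal A\otimes_CF)\cong\{f\in F^\times:\ \operatorname{ind}(\mathcal A/\mathfrak p\mathcal A)\mid v_{\mathfrak p}(f)\text{ for all }\mathfrak p\},\tag{1}$$
*where $\mathfrak p$ runs over the maximal ideals of $C$.*

**Corollary.** *The uniqueness statement of the Ritter–Weiss main conjecture holds unconditionally. Hence the full conjecture holds whenever $\mu=0$.*

### Higher dimension

Let $G$ be a compact $p$-adic Lie group with a closed normal subgroup $H$ such that $\Gamma=G/H\cong\mathbb Z_p$. We recall the setting of [CFKSV].

Let $S$ be the Ore set of those $s\in\Lambda(G)$ for which $\Lambda(G)/\Lambda(G)s$ is finitely generated over $\Lambda(H)$, and let $S^*=\bigcup_n p^nS$. Let $\mathfrak M_H(G)$ be the category of finitely generated $S^*$-torsion modules. Modulo its $p$-power torsion, each such module is finitely generated over $\Lambda(H)$. There is a boundary map
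$$\partial:K_1(\Lambda(G)_{S^*})\to K_0(\mathfrak M_H(G)),$$
which sends the class of a matrix over $\Lambda(G)$ to the class of its cokernel. For a continuous representation $\rho:G\to GL_n(\mathcal O')$, with $\mathcal O'/\mathcal O$ finite, the map $g\mapsto\rho(g)\otimes\bar g$ and the determinant give
$$\Phi_\rho:K_1(\Lambda(G)_{S^*})\to\operatorname{Frac}(\mathcal O'[[\Gamma]])^\times .$$
The value $\xi(\rho)$ is the value of $\Phi_\rho(\xi)$ at the trivial character.

For $G$ without $p$-torsion, Conjecture 4.8 of [CFKSV] predicts that $\xi$ comes from $\Lambda(G)^\times$ if all $\Phi_\rho(\xi)$ are units of $\mathcal O'[[\Gamma]]$. It also predicts that $\xi$ is represented by an element of $\Lambda(G)$ if all $\Phi_\rho(\xi)$ are integral. Instances for characteristic elements of special modules are proved in [Li].

**Theorem B.** *Suppose that $G$ has a closed subgroup, not contained in $H$, which is a non-abelian $\mathbb Z_p\rtimes\mathbb Z_p$ or the Heisenberg group over $\mathbb Z_p$. Then $K_1(\Lambda(G)_{S^*})$ contains a free abelian subgroup $W$ of rank $2^{\aleph_0}$ such that:*

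1. *$\Phi_\rho(\xi)=1$ for every $\xi\in W$ and every continuous $\rho$;*
2. *$\partial$ is injective on $W$;*
3. *no $\xi\neq1$ in $W$ is represented by a matrix over $\Lambda(G)[1/p]$.*

The hypothesis holds for every open subgroup of $GL_2(\mathbb Z_p)$: use $\left(\begin{smallmatrix}1&p^N\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(1+p^N,1)$ for large $N$.

**Corollary.** *Conjecture 4.8 of [CFKSV] is false, and remains false after inverting $p$. It fails for $\operatorname{Gal}(\mathbb Q(E[p^\infty])/\mathbb Q)$ for every non-CM elliptic curve $E/\mathbb Q$ and every $p\ge5$. If one element has the interpolation property required of the $p$-adic $L$-function of $E$ in [CFKSV, §5], then $2^{\aleph_0}$ elements with pairwise distinct boundaries have it.*

Thus the $GL_2$ main conjecture can only hold in the form "*some* interpolating element is a characteristic element". We make no claim about that statement.

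### Sources of the methods

Section 2 uses the order and the filtration of [RW3]. We compute the graded reduced norm by means of the Cartier operator, in the spirit of Kato's higher local class field theory. All the missing levels are then handled by elements that Sen [Sen] introduced to study wild automorphisms.

The passage to the division algebra in Section 3 is modelled on Platonov and Yanchevskii's treatment of twisted polynomial rings. Weierstrass division (cf. [Ve]) replaces polynomial division.

The construction in Section 5 was suggested by Pollack's half-logarithms [Po].

## 2. A two-commutator theorem

Let $E/L$ be a totally ramified cyclic extension of $p$-adic fields of degree $n=p^k$. Let $\sigma$ generate its Galois group, let $\mathbb F$ be the residue field, and let $\pi$ be a uniformiser of $E$. Put $\mathcal Z=\mathcal O_L[[z-1]]$, $F=\operatorname{Frac}\mathcal Z$, and
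$$\Delta=\bigoplus_{j=0}^{n-1}\mathcal O_E[[z-1]]\,\gamma^j,\qquad \gamma a=\sigma(a)\gamma,\quad\gamma^n=z .$$
This is a compact $\mathcal Z$-order in a cyclic $F$-algebra. The reduced norm of $u\in\Delta$ is the determinant of right multiplication by $u$ on the left $\mathcal O_E[[z-1]]$-module $\Delta$. In particular it is continuous.

**Theorem 2.1.** *The map $\operatorname{nr}:\Delta^\times\to\mathcal Z^\times$ is surjective. Every element of its kernel equals $[\pi^{-1},x]\,[\gamma,y]$ for some $x,y\in\Delta^\times$.*

### Filtrations

We have $\pi\Delta=\Delta\pi$ and $\Omega:=\Delta/\pi\Delta=\mathbb F[[\gamma-1]]$. Since $\sigma\pi/\pi\equiv1 \bmod \pi$, the graded ring for the $\pi$-adic filtration is commutative.

For $i\ge1$ put $U^i=1+\pi^i\Delta$. Then $U^i/U^{i+1}$ is central in $\Delta^\times/U^{i+1}$. The leading term map $\ell_i(1+\pi^ix)=\bar x$ identifies it with $\Omega$.

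Let $\Omega_s=\mathbb F[[\gamma^{p^s}-1]]$, the ring of $p^s$-th powers in $\Omega$. Let $\operatorname{pr}_s$ be the projection of $\Omega=\bigoplus_{0\le j<p^s}\Omega_s\gamma^j$ onto $\Omega_s$. The monomials $c\gamma^j$, with $c\in\mathbb F$ and $j\ge0$, topologically generate the additive group $\Omega$. Those with $p^s\nmid j$ topologically generate $\ker\operatorname{pr}_s$. We write $[c]\in\mathcal O_L$ for the Teichmüller lift.

Let $E_s\subset E$ have degree $p^s$ over $L$, and put $\pi_s=N_{E/E_s}\pi$. Put $V^m=1+\pi_0^m\mathcal Z$, so that $V^m/V^{m+1}\cong\Omega_k$.

We use the following facts from [Se, Ch. IV and V §7]. There are integers $0<t_0<\dots<t_{k-1}$ with
$$v_E(\sigma^j\pi/\pi-1)=t_s\quad\text{whenever }v_p(j)=s<k.\tag{2}$$
Put $t_{-1}=0$ and $t_k=\infty$. The Herbrand function $\varphi$ of $E/L$ has slope $p^{-r}$ on $[t_{r-1},t_r]$. The Hasse–Arf theorem says that each $\varphi(t_s)$ is an integer, that is,
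$$t_s\equiv t_{s-1}\pmod{p^s}\qquad(0\le s<k).\tag{3}$$
The extension $E_{s+1}/E_s$ has ramification break $t_s$. The Herbrand function $\varphi_s$ of $E_s/L$ equals $\varphi$ on $[0,t_s]$ and is strictly larger on $(t_s,\infty)$.

For $r<k$ define $\lambda_r\in\mathbb F^\times$ by $\sigma^{p^r}\pi/\pi\equiv1+[\lambda_r]\pi^{t_r} \bmod \pi^{t_r+1}$.

### The graded reduced norm

Fix $r$ and put $\delta=\gamma^{p^r}$. On $\Omega_r$ define
$$\mathsf D=\delta\,\frac{d}{d\delta},\qquad \mathsf Cg=(\operatorname{pr}_{r+1}g)^{1/p}.$$
Under $g\mapsto g\,d\delta/\delta$, the map $\mathsf C$ is the Cartier operator.

**Lemma 2.2.** *The map $1-\mathsf C:\Omega_r\to\Omega_r$ is surjective. Each element of its kernel is $\mathsf Dx/x$ for some $x\in\Omega_r^\times$.*

*Proof.* We have $\mathsf C(c\delta)=0$ and $\mathsf C(h^p)=h$. So for $h\in(\delta-1)\Omega_r$,
$$(1-\mathsf C)\Big(-\sum_{j\ge1}h^{p^j}\Big)=h.$$
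Since $\Omega_r=\mathbb F\delta+(\delta-1)\Omega_r$, surjectivity follows.

If $\mathsf Cg=g$, Cartier's theorem [GS, §9.2] gives $g=\mathsf Dx/x$ with $x=(\delta-1)^hx_0$, where $h\in\mathbb Z$ and $x_0\in\Omega_r^\times$. As $g$ has no pole, $p\mid h$. Hence $g=\mathsf Dx_0/x_0$. ∎

**Proposition 2.3.** *We have $\operatorname{nr}(u)\equiv\bar u^{\,n} \bmod \pi_0$ for $u\in\Delta$, and $\operatorname{nr}(U^i)\subset V^{\lceil\varphi(i)\rceil}$ for $i\geq1$.*

*Suppose that $t_{r-1}<i\le t_r$ and that $m=\varphi(i)$ is an integer. Let*
$$N_i:\Omega=U^i/U^{i+1}\to V^m/V^{m+1}=\Omega_k$$
*be the induced map. Then $N_i=N_i\circ\operatorname{pr}_r$, and there is $\beta\in\mathbb F^\times$ such that for all $g\in\Omega_r$,*
$$N_i(g)=\beta\, g^{p^{k-r}}\quad\text{if }i<t_r,\qquad N_i(\lambda_rg)=\beta\,(g-\mathsf Cg)^{p^{k-r}}\quad\text{if }i=t_r .$$

*Proof.* Modulo $\pi$, the determinant defining $\operatorname{nr}$ is the norm of the purely inseparable extension $\Omega/\Omega_k$. This gives the first assertion.

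Consider $u=1+[c]\pi^i\gamma^j$ and put $s=\min(v_p(j),k)$. Right multiplication by $u-1$ has a monomial matrix with $p^s$ cycles, each of odd length $p^{k-s}$. The products of the entries along the cycles are the conjugates of $\pi_s^iY$, where $Y=([c]\gamma^j)^{p^{k-s}}\in\mathcal Z$. Hence
$$\operatorname{nr}(u)=N_{E_sF/F}(1+\pi_s^iY).\tag{4}$$

Let $\widehat F$ be the $\pi_0$-adic completion of $F$. The extension $E_{h+1}\widehat F/E_h\widehat F$ is totally ramified and cyclic of degree $p$, with break $t_h$. By [Se, V §3, Props. 4 and 5], for integral $x$ and $e\ge1$ the norm of $1+\pi_{h+1}^ex$ is $1+\pi_h^{e'}x'$, where $x'$ is integral and:

* if $e<t_h$, then $e'=e$ and $\bar x'=\bar x^p$;
* if $e=t_h$, then $e'=e$ and $\bar x'=\bar x^p-\varepsilon_h\bar x$;
* if $e>t_h$, then $e'=t_h+\lceil(e-t_h)/p\rceil$, and $\bar x'=\beta_{h,e}\bar x$ when $p\mid e-t_h$.

The constants $\varepsilon_h$ and $\beta_{h,e}$ lie in $\mathbb F^\times$. Up to sign they are the leading coefficients of the trace of $\pi_{h+1}^e$.

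Applying these rules to (4) gives $\operatorname{nr}(u)\in V^{\lceil\varphi_s(i)\rceil}\subset V^{\lceil\varphi(i)\rceil}$. The elements $1+[c]\pi^{i'}\gamma^j$ with $i'\ge i$ topologically generate $U^i$, so the second assertion follows.

Now assume $\varphi(i)\in\mathbb Z$, and put $f=c\gamma^j$. If $s<r$, then $\varphi_s(i)>m$, so $N_i(f)=0$.

Suppose $s\geq r$. Taking the norm from $E_s$ down to $E_r$ preserves the exponent $i$. It turns the coefficient $\bar Y=f^{p^{k-s}}$ into $f^{p^{k-r}}$, with an extra term $-\varepsilon_rf^{p^{k-r-1}}$ exactly when $i=t_r$ and $s>r$. From $E_r$ down to $L$ only the third rule is used. Its divisibility condition holds at each step, by (3) and because $p^r\mid i-t_{r-1}$. These steps multiply the coefficient by some $\beta'\in\mathbb F^\times$ depending only on $i$.

By additivity and continuity, for all $f\in\Omega$,
$$N_i(f)=\beta'\Big((\operatorname{pr}_rf)^{p^{k-r}}-\varepsilon_r(\operatorname{pr}_{r+1}f)^{p^{k-r-1}}\Big),$$
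where the second term is present only if $i=t_r$.

In that case $\sigma^{p^r}\pi/\pi$ has reduced norm $1$, so $N_i(\lambda_r)=0$. This gives $\varepsilon_r\lambda_r^{p^{k-r-1}}=\lambda_r^{p^{k-r}}$, and the stated formula follows. ∎

### Commutators

For $a\in\{\pi^{-1},\gamma\}$ put
$$P_i(a)=\{\ell_i([a,x]):\ x\in\Delta^\times,\ [a,x]\in U^i\}.$$
We have the identity
$$[a,xx']=[a,x]\cdot x[a,x']x^{-1}.\tag{5}$$
Together with compactness, it shows that $P_i(a)$ is a closed subgroup of $\Omega$. If $axa^{-1}-x=\pi^iw$ with $w\in\Delta$, then $[a,x]\in U^i$ and $\ell_i([a,x])=\bar w/\bar x$.

**Proposition 2.4.** *If $u\in U^i$ and $\operatorname{nr}(u)=1$, then $\ell_i(u)\in P_i(\pi^{-1})+P_i(\gamma)$.*

*Proof.* Let $t_{r-1}<i\le t_r$. We prove three claims.

*(a) If $\varphi(i)\notin\mathbb Z$, then $P_i(\gamma)=\Omega$.* Here $s=v_p(i-t_{r-1})$ is less than $r$. By (3), $t_{r-1}\equiv t_s \bmod p^{s+1}$. So the positive integer $\mu=i-t_s$ also satisfies $v_p(\mu)=s$. Following Sen, put
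$$b=\pi\cdot\sigma(\pi)\cdots\sigma^{\mu-1}(\pi).$$
By (2), $\sigma b-b=b\,(\sigma^\mu\pi/\pi-1)$ has valuation exactly $\mu+t_s=i$. For $y=1+[c]\,b\gamma^j$ we have
$$\gamma y\gamma^{-1}-y=[c](\sigma b-b)\gamma^j.$$
Hence $P_i(\gamma)$ contains all monomials.

*(b) $\ker\operatorname{pr}_r\subset P_i(\pi^{-1})$.* Let $v_p(j)=s<r$, so that $i>t_s$. For $x=1+[c]\pi^{i-t_s}\gamma^j$ we have
$$\pi^{-1}x\pi-x=[c]\pi^{i-t_s}(\sigma^j\pi/\pi-1)\gamma^j .$$
By (2), $P_i(\pi^{-1})$ contains $\mathbb F\gamma^j$.

*(c) If $i=t_r$, then $\lambda_r\ker(1-\mathsf C)\subset P_i(\pi^{-1})$.* With $\delta=\gamma^{p^r}$,
$$\pi^{-1}\delta^j\pi=(\sigma^{p^rj}\pi/\pi)\,\delta^j\equiv(1+j[\lambda_r]\pi^i)\,\delta^j \mod \pi^{i+1}.$$
By linearity and continuity, for every $x\in\mathcal O_L[[\delta-1]]^\times$ the commutator $[\pi^{-1},x]$ lies in $U^i$ and has leading term $\lambda_r\mathsf D\bar x/\bar x$. Now apply Lemma 2.2.

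If $\varphi(i)\notin\mathbb Z$, the proposition follows from (a). Otherwise $\ell_i(u)\in\ker N_i$, and this kernel lies in $P_i(\pi^{-1})$ by (b), (c) and Proposition 2.3. ∎

*Proof of Theorem 2.1.* The map $\bar u\mapsto\bar u^{\,n}$ is a bijection $\Omega^\times\to\Omega_k^\times$. Every integer $m\ge1$ is $\varphi(i)$ for an integer $i$, and $N_i$ is surjective by Proposition 2.3 and Lemma 2.2. So the compact group $\operatorname{nr}(\Delta^\times)$ is dense in $\mathcal Z^\times$, hence equal to it.

Let $\operatorname{nr}(u)=1$. Then $u\in U^1$. Suppose that $u=[\pi^{-1},x][\gamma,y]\,u_i$ with $u_i\in U^i$. Then $\operatorname{nr}(u_i)=1$. By Proposition 2.4,
$$u_i\equiv[\pi^{-1},x'][\gamma,y'] \mod U^{i+1},$$
with both commutators in $U^i$. By (5) and the centrality of $U^i/U^{i+1}$,
$$u\equiv[\pi^{-1},xx']\,[\gamma,yy'] \mod U^{i+1}.$$
By induction, $u$ lies in the closure of $\{[\pi^{-1},x][\gamma,y]: x,y\in\Delta^\times\}$. This set is compact, so it contains $u$. ∎

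## 3. From the order to the division algebra

For a continuous character $\chi:\operatorname{Gal}(\bar L/L)\to\mathbb Q/\mathbb Z$, let $(\chi,f)$ denote the class of the associated cyclic algebra. It is bilinear in $\chi$ and $f$.

**Lemma 3.1.** *Let $E/L$ be a cyclic extension of $p$-adic fields of degree $n$, with generator $\sigma$ and character $\chi$ such that $\chi(\sigma)=1/n$. Let $B$ be a central simple $E$-algebra, with an automorphism $\tau$ extending $\sigma$. Let $\alpha\in\operatorname{Br}(L)$ be any class with $\alpha_E=[B]$.*

*Then $P=B[y^{\pm1};\tau]$ is an Azumaya algebra over $L[z^{\pm1}]$ of class $(\chi,z)+\alpha$, for some $z\in B^\times y^n$.*

Such an $\alpha$ always exists, since restriction of Brauer groups of local fields is surjective.

*Proof.* Let $A_0$ represent $-\alpha$, so that $B\otimes_LA_0\cong M_h(E)$. By Skolem–Noether there is $g\in GL_h(E)$ such that $y'=gy$ acts on $M_h(E)$ by applying $\sigma$ to the entries. Thus
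$$P\otimes_LA_0=M_h\big(E[y'^{\pm1};\sigma]\big).$$
This is Azumaya over $L[z^{\pm1}]$, with $z=y'^n$, and has class $(\chi,z)$. Since $P$ is the centraliser of $A_0$ in it, the lemma follows. ∎

**Theorem 3.2.** *Let $L$ be a $p$-adic field, $\mathcal Z=\mathcal O_L[[z-1]]$, $C=\mathcal Z[1/p]$ and $F=\operatorname{Frac}C$. Let $\chi$ have $p$-power order and let $\alpha\in\operatorname{Br}(L)$. Then (1) holds for every Azumaya $C$-algebra $\mathcal A$ of class $(\chi,z)+\alpha$.*

*Proof.* The ring $C$ is a principal ideal domain, so $\operatorname{Br}(C)$ injects into $\operatorname{Br}(F)$. The assertion is Morita invariant, so it suffices to prove it for one algebra in the given class.

**Step 1: we may assume that $\chi$ is totally ramified.** View $\chi$ as a character of $L^\times$. Let $\chi_u$ be the unramified character that agrees with $\chi$ on a fixed uniformiser. Then $\chi-\chi_u$ is totally ramified of $p$-power order. By Hensel's lemma, every unit of $\mathcal Z$ is a norm from $\mathcal O_{L'}[[z-1]]$ when $L'/L$ is unramified. Hence $(\chi_u,z)=0$.

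From now on, $E$, $\sigma$, $n$ and $\pi$ are attached to $\chi$ as in Section 2.

**Step 2: a model.** Let $B$ be the division algebra of class $\alpha_E$, and let $d$ be its index. Let $L'/L$ be unramified of degree $d$ and put $E'=EL'$. Extend $\sigma$ to $E'$ trivially on $L'$. For a suitable generator $\eta$ of $\operatorname{Gal}(E'/E)=\operatorname{Gal}(L'/L)$, the maximal order of $B$ is
$$\mathcal O_B=\bigoplus_{i=0}^{d-1}\mathcal O_{E'}\Pi^i,\qquad\Pi a=\eta(a)\Pi,\quad\Pi^d=\pi .$$

Principal units in unramified extensions are cohomologically trivial. So there is a principal unit $w\in E'$ with $N_{E'/E}w=\sigma\pi/\pi$. Then $\tau|_{E'}=\sigma$ and $\tau(\Pi)=w\Pi$ define an automorphism of $\mathcal O_B$.

Since $N_{E'/L}w=1$, we can write $N_{E'/L'}w=e/\eta(e)$ with a principal unit $e\in L'$. Then $\tau^n$ is conjugation by $e$, so $e^{-1}\gamma^n$ is central in $B[\gamma^{\pm1};\tau]$.

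By Lemma 3.1, this algebra has class $(\chi,ae^{-1}\gamma^n)+\alpha$ for some $a\in L^\times$. As $E/L$ is totally ramified of $p$-power degree, we may multiply $a$ by a norm and assume that it is a principal unit. Put $z=ae^{-1}\gamma^n$ and
$$\Sigma=\mathcal O_B[\gamma^{\pm1};\tau]\otimes_{\mathcal O_L[z^{\pm1}]}\mathcal Z,\qquad R=\Sigma[1/p],\qquad D=R\otimes_CF .$$
Then $R$ is an Azumaya $C$-algebra in the required class.

Since $ae^{-1}$ is a principal unit, $\mathcal Z':=\mathcal O_{L'}[[z-1]]$ equals $\mathcal O_{L'}[[\gamma^n-1]]$. Hence
$$\Sigma=\bigoplus_{i=0}^{d-1}\Delta'\,\Pi^i,$$
where $\Delta'$ is the order of Section 2 for $E'/L'$, with centre $\mathcal Z'$. Conjugation by $\Pi$ preserves $\Delta'$, because $\Pi\gamma\Pi^{-1}=w^{-1}\gamma$. It acts on $\mathcal Z'=\mathcal O_{L'}\otimes_{\mathcal O_L}\mathcal Z$ by $\eta$.

Thus $\Pi\Sigma=\Sigma\Pi$ and $\Sigma/\Pi\Sigma=\mathbb F'[[\gamma-1]]$, where $\mathbb F'$ is the residue field of $L'$. It follows that $R$ is a domain. Each of its nonzero elements is uniquely $\Pi^jx$ with $x\in\Sigma\setminus\Pi\Sigma$, and $R^\times=\Pi^{\mathbb Z}\Sigma^\times$.

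**Step 3: $\operatorname{nr}:R^\times\to C^\times$ is surjective with kernel $[R^\times,R^\times]$.** The algebra $\Delta'\otimes_{\mathcal Z}F$ is the centraliser of $L'F$ in $D$. So on $\Delta'$ we have $\operatorname{nr}=N_{\mathcal Z'/\mathcal Z}\circ\operatorname{nr}'$, where $\operatorname{nr}'$ is the reduced norm of $\Delta'$. By Theorem 2.1, $\operatorname{nr}(\Sigma^\times)=\mathcal Z^\times$.

Also $\operatorname{nr}(\Pi)^d=\operatorname{nr}(\pi)=\pi_0^d$, so $\operatorname{nr}(\Pi)\in\pi_0\mathcal Z^\times$. This proves surjectivity and shows that the kernel lies in $\Sigma^\times=\Delta'^\times(1+\Pi\Sigma)$.

Let $\omega\in L'$ be the Teichmüller lift of a generator of $\mathbb F'^\times$. It is central in $\Delta'$, and $\omega\Pi^i\omega^{-1}=\omega_i\Pi^i$ with $\omega_i=\omega/\eta^i(\omega)$. If $d\nmid i$, then $\omega_i-1$ is a unit.

We claim that for every $u_1\in1+\Pi\Sigma$ there is $x\in1+\Pi\Sigma$ with
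$$(\omega x\omega^{-1})^{-1}u_1x\in1+\pi\Delta' .$$
Suppose the left side is congruent to $u'(1+b\Pi^i)$ modulo $\Pi^{i+1}$, with $u'\in1+\pi\Delta'$ and $b\in\Delta'$. If $d\mid i$, absorb the second factor into $u'$. Otherwise remove it by replacing $x$ with $x\big(1+(\omega_i-1)^{-1}b\Pi^i\big)$. The process converges, which proves the claim.

Consequently, every $u\in R^\times$ of reduced norm $1$ is congruent modulo $[R^\times,R^\times]$ to some $u'\in\Delta'^\times$. Then $N_{\mathcal Z'/\mathcal Z}(\operatorname{nr}'u')=1$. Hilbert 90 for the Galois extension of local rings $\mathcal Z'/\mathcal Z$ gives $\operatorname{nr}'u'=\eta(v)/v$ with $v\in\mathcal Z'^\times$.

By Theorem 2.1, $v=\operatorname{nr}'y$ for some $y\in\Delta'^\times$. Then $u'[\Pi,y]^{-1}\in\Delta'^\times$ lies in the kernel of $\operatorname{nr}'$. By Theorem 2.1 again, it belongs to $[R^\times,R^\times]$.

**Step 4: $R$ is Euclidean.** Put $X=\gamma-1$. For $x\in\Sigma\setminus\Pi\Sigma$, define $\deg(\Pi^jx)$ to be the order of vanishing of $\bar x\in\mathbb F'[[X]]$. If $\deg x=m$, then
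$$\Sigma=\Sigma x+\sum_{i<m}\mathcal O_BX^i+\Pi\Sigma.$$
The sum of the first two terms is compact and stable under left multiplication by $\Pi$, so it equals $\Sigma$. Therefore
$$R=Rx+\sum_{i<m}BX^i,$$
and the nonzero elements of the last sum have degree less than $m$.

Hence left ideals of $R$ are principal, and row reduction shows that $R^\times\to K_1(R)$ is surjective. By Step 3, $\operatorname{nr}:K_1(R)\to C^\times$ is an isomorphism.

**Step 5: localisation.** For each maximal ideal $\mathfrak p$ of $C$, the algebra $R/\mathfrak pR$ is central simple of degree $N=nd$. Let $s_{\mathfrak p}$ be its index. Its unique simple module $S_{\mathfrak p}$ has dimension $Ns_{\mathfrak p}$ over $C/\mathfrak p$. The localisation sequence for the regular noetherian ring $R$ is
$$K_1(R)\to K_1(D)\xrightarrow{(\partial_{\mathfrak p})}\bigoplus_{\mathfrak p}\mathbb Z\,[S_{\mathfrak p}]\to0 .$$
The last map is surjective because each $S_{\mathfrak p}$ has the form $R/Rx$.

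For $0\ne x\in R$, right multiplication by $x$ on the $C$-module $R$ has determinant $\operatorname{nr}(x)^N$. So the length of $R/Rx$ at $\mathfrak p$ is $Nv_{\mathfrak p}(\operatorname{nr}x)$. Therefore
$$v_{\mathfrak p}\circ\operatorname{nr}=s_{\mathfrak p}\,\partial_{\mathfrak p}.$$
An element of $K_1(D)$ of reduced norm $1$ thus comes from $K_1(R)$, and is trivial by Step 4. The same formula and Step 4 give the image stated in (1). ∎

## 4. Proof of Theorem A

Let $\gamma$ topologically generate a complement of $H$ in $G$. Choose a power $q$ of $p$ such that $t=\gamma^q$ is central. Then
$$\Lambda(G)[1/p]=K[H\rtimes\gamma^{\mathbb Z}]\otimes_{K[t^{\pm1}]}\mathcal O[[t-1]][1/p].$$

Conjugation by $\gamma$ permutes the simple factors of $K[H]$. Let $B$ be a factor whose orbit has length $w$. That orbit gives a direct factor $M_w(P)$ of $K[H\rtimes\gamma^{\mathbb Z}]$, where $P=B[y^{\pm1};\tau]$, $y=\gamma^w$, and $\tau$ is conjugation by $y$.

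On the centre of $B$, the automorphism $\tau$ has order $n$ dividing $q/w$. Let $L\supset K$ be its fixed field. By Lemma 3.1, $P$ is Azumaya over $L[z^{\pm1}]$ of class $(\chi,z)+\alpha$, with $\chi$ of $p$-power order. Put $q'=q/(wn)$. Comparing degrees in $y$ gives
$$z^{q'}=ct\qquad\text{for some }c\in L^\times .$$

*We claim that $q'\mid v_L(c)$.* The algebra $M_w(P)/(t-1)$ is a nonzero direct factor of the group algebra over $K$ of a finite group. The central character of one of its absolutely irreducible representations embeds $L$ into some field $K(\mu_N)$. It sends $z$ to an element $x$ of that field with $x^{q'}=c$.

Let $N'$ be the prime-to-$p$ part of $N$, and put $L_1=L(\mu_{pN'})$. The ramification index of $L_1/L$ is prime to $p$, and $x\in L_1(\mu_{p^\infty})$. Since $p$ is odd, $\operatorname{Gal}(L_1(\mu_{p^\infty})/L_1)\cong\mathbb Z_p$. Let $g$ be a topological generator.

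The map $\zeta\mapsto g\zeta/\zeta$ is surjective on $\mu_{p^\infty}$, and $gx/x\in\mu_{q'}$. So $x/\zeta\in L_1$ for some $\zeta\in\mu_{p^\infty}$. Thus $v_L(x)=v_L(c)/q'$ has denominator prime to $p$, which proves the claim.

We can now write $c=b^{q'}c_1$, with $b\in L^\times$ and $c_1$ a principal unit. Replace $z$ by $z/b$ and $\alpha$ by $\alpha+(\chi,b)$. Then $t=c_1^{-1}z^{q'}$, so $t-1\equiv(z-1)^{q'}$ modulo the maximal ideal of $\mathcal O_L$. Since $\mathcal O_L[z^{\pm1}]$ is finite over $\mathcal O[t^{\pm1}]$, it follows that
$$\mathcal O_L[z^{\pm1}]\otimes_{\mathcal O[t^{\pm1}]}\mathcal O[[t-1]]=\mathcal O_L[[z-1]].$$

So $\Lambda(G)[1/p]$ is a product of algebras $\mathcal A$ as in Theorem 3.2, and $\mathcal Q(G)$ is the product of the corresponding algebras $\mathcal A\otimes_CF$. Theorem A follows. ∎

## 5. Proof of Theorem B

### Units supported on prescribed levels

The hypothesis gives a pro-$p$ subgroup $J=A\rtimes\gamma^{\mathbb Z_p}$ of $G$, with $A\subset H$ abelian and $\gamma\notin H$. It also gives $a\in A$ such that $c=[\gamma,a]$ has infinite order and one of the following holds:

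* $A=a^{\mathbb Z_p}$ and $\gamma a\gamma^{-1}=a^\kappa$, with $1\ne\kappa\in1+p^2\mathbb Z_p$;
* $A=a^{\mathbb Z_p}c^{\mathbb Z_p}$ and $c$ is central in $J$. In this case put $\kappa=1$.

In the first case, $A\subset H$ because $\Gamma$ is abelian and torsion-free, and we replace $\gamma$ by $\gamma^p$ to get the condition on $\kappa$. In the second case, take for $A$ the intersection of the Heisenberg group with $H$.

Put $\langle j\rangle=1+\kappa+\dots+\kappa^{j-1}$. The map $j\mapsto\langle j\rangle$ induces a permutation of $\mathbb Z/p^l$ for every $l$.

For a continuous character $\theta:A\to\overline{\mathbb Q}_p^\times$, put $\zeta=\theta(c)$ and $\theta_j(x)=\theta(\gamma^jx\gamma^{-j})$. Then
$$\theta_j(a)=\theta(a)\,\zeta^{\langle j\rangle},\qquad\theta_j(c)=\zeta^{1+(\kappa-1)\langle j\rangle}.$$
So the orbit of $\theta$ is finite exactly when $\zeta$ has finite order $p^l$, and it then has $p^l$ elements. We call $l$ the *level* of $\theta$.

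For $m\geq1$ put
$$\mu_m=a^{p^m}\big(c^{p^{m-1}}-1\big)\in\mathbb Z_p[[A]].$$
Let $\theta$ have level $l$. Since $1+(\kappa-1)/p$ is a unit,
$$\sum_{j=0}^{p^l-1}\theta_j(\mu_m)=\theta(a)^{p^m}\big(\zeta^{p^{m-1}}-1\big)\sum_{b\bmod p^l}\zeta^{p^mb}.$$
This is zero if $m\ne l$ and nonzero if $m=l$.

The $\mu_m$ tend to $0$. So for every $I\subset\mathbb N=\{1,2,\dots\}$ we may define
$$u_I=\exp\Big(p\sum_{m\in I}\mu_m\Big)\in1+p\,\mathbb Z_p[[A]].$$
The exponential is an injective homomorphism on $p\overline{\mathbb Z}_p$. Hence, for $\theta$ of level $l$,
$$N_\theta(u_I):=\prod_{j=0}^{p^l-1}\theta_j(u_I)=\begin{cases}1&\text{if }l\notin I,\\ \epsilon_\theta&\text{if }l\in I,\end{cases}\tag{6}$$
where $\epsilon_\theta$ is independent of $I$ and is not a root of unity.

Put $s_I=1-u_I\gamma$ and $M_I=\Lambda(G)/\Lambda(G)s_I$. Let $G_1=H\rtimes\gamma^{\mathbb Z_p}$, an open normal subgroup of $G$, and let $f$ be its index.

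Let $\gamma$ act on the left $\Lambda(H)$-module $\Lambda(H)$ by
$$x\mapsto\gamma x\gamma^{-1}u_I^{-1}.\tag{7}$$
Since $u_I\equiv1\bmod p$, this extends to a continuous action of $G_1$, and $s_I$ kills $1$. The module $\Lambda(G_1)/\Lambda(G_1)s_I$ is generated by $1$ over $\Lambda(H)$, so it is isomorphic to this one.

The module $M_I$ is induced from it. Hence $M_I$ is free of rank $f$ over $\Lambda(H)$, and $s_I\in S$. For disjoint $I,I'\subset\mathbb N$ define
$$\xi_{I,I'}=\frac{[s_I]\,[s_{I'}]}{[s_{I\cup I'}]\,[s_\emptyset]}\in K_1(\Lambda(G)_{S^*}).$$

**Lemma 5.1.** *$\Phi_\rho(\xi_{I,I'})=1$ for every continuous representation $\rho$.*

*Proof.* We have $\Phi_\rho(s_I)=\det(1-\rho(u_I\gamma)\bar\gamma)$. This is a product over the irreducible constituents of $\rho|_J$ over $\overline{\mathbb Q}_p$.

In such a constituent, $A$ has a common eigenvector $v$. Its character $\theta$ has finite orbit, and hence a level $l$. We may choose $v$ to be also an eigenvector of $\gamma^{p^l}$, with eigenvalue $\lambda$. Then $v,\gamma v,\dots,\gamma^{p^l-1}v$ is a basis of the constituent, and the corresponding factor of the determinant is
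$$1-\lambda N_\theta(u_I)\,\bar\gamma^{p^l}.$$
The level $l$ lies in at most one of $I$ and $I'$. By (6), the four factors coming from $\xi_{I,I'}$ cancel. ∎

### Separating the modules $M_I$

Choose an open uniform subgroup $H_0\subset H$ that is normal in $G$, and put $H_n=H_0^{p^n}$. For $M\in\mathfrak M_H(G)$, let $\operatorname{rk}M$ be its rank over $\Lambda(H_0)$. This is a finite, additive invariant.

Let $\overline{\mathfrak M}$ be the quotient of $\mathfrak M_H(G)$ by the Serre subcategory of modules of rank $0$. Every object $M$ of $\overline{\mathfrak M}$ has length at most $\operatorname{rk}M$. So $K_0(\overline{\mathfrak M})$ is the free abelian group on the simple objects.

**Lemma 5.2.** *If $[M_I]=[M_{I'}]$ in $K_0(\overline{\mathfrak M})$, then $I$ and $I'$ differ by a finite set.*

*Proof.* Put $M^{(n)}=M_{H_n}\otimes_{\mathcal O}K$. Harris's theorem ([Ha]; see also [BLLS, Thm. 2.1]), applied to $M$ modulo its $p$-power torsion, states that
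$$\dim_KM^{(n)}=\operatorname{rk}(M)\,[H_0:H_n]+o([H:H_n]).\tag{8}$$
Let $d_n(M)$ be the number of eigenvalues of $\gamma$ on $M^{(n)}$ that are not roots of unity, counted with multiplicity and divided by $[H:H_n]$.

An exact sequence $0\to M'\to M\to M''\to0$ gives an exact sequence
$$M'^{(n)}\to M^{(n)}\to M''^{(n)}\to0.$$
By (8), the kernel of the first map has dimension $o([H:H_n])$. So $M\mapsto(d_n(M))_n$ is additive modulo null sequences. By (8) it also sends modules of rank $0$ to null sequences. It therefore defines a homomorphism from $K_0(\overline{\mathfrak M})$ to real sequences modulo null sequences.

We compute $d_n(M_I)$. Let $A_n$ be the image of $A$ in $H/H_n$, and choose $N$ such that $\gamma^{p^N}$ is central in $G/H_n$. By (7), its action on $M_I^{(n)}$ is a sum of $f$ copies of right multiplication by
$$\prod_{0\le j<p^N}(\gamma^ju_I\gamma^{-j})^{-1}$$
on $K[H/H_n]$. The eigenvalues are the numbers $N_\theta(u_I)^{-p^{N-l}}$, where $\theta$ runs over the characters of $A_n$ and $l$ is the level of $\theta$. Each character contributes with multiplicity $f\,[H:H_n]/|A_n|$.

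Let $p^{l_n}$ be the order of $c$ in $A_n$. For $1\le l\le l_n$, the proportion of characters of $A_n$ of level $l$ is $(p-1)p^{l-1-l_n}$. By (6),
$$d_n(M_I)=f\,(p-1)\sum_{l\in I,\ l\le l_n}p^{\,l-1-l_n}.$$
If $l_n$ lies in exactly one of $I$ and $I'$, this gives
$$|d_n(M_I)-d_n(M_{I'})|\ge\frac{p-1}{p}-\frac1p\ge\frac13.$$
Finally, $l_n\to\infty$ and $l_{n+1}\le l_n+1$, so every sufficiently large integer is some $l_n$. The lemma follows. ∎

### Conclusion

Let $\operatorname{div}$ be the composite of $\partial$ with the map to $K_0(\overline{\mathfrak M})$. Let $\Xi$ be the group generated by all the $\xi_{I,I'}$, and put $V=\operatorname{div}\Xi$. We claim that $|V|=2^{\aleph_0}$.

Suppose that $|V|<2^{\aleph_0}$. Let $\mathcal S$ be the set of simple objects that occur in $[M_\emptyset]$ or in some element of $V$. Then $|\mathcal S|<2^{\aleph_0}$.

Let $\nu(I)$ be the number of composition factors of $M_I$ in $\overline{\mathfrak M}$ that lie outside $\mathcal S$. For disjoint $I$ and $I'$ we have
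$$[M_I]+[M_{I'}]-[M_{I\cup I'}]-[M_\emptyset]\in V,$$
and hence $\nu(I\cup I')=\nu(I)+\nu(I')$.

Partition $\mathbb N$ into $\nu(\mathbb N)+1$ infinite sets. One of them, say $I_0$, has $\nu(I_0)=0$, and then $\nu(I)=0$ for every $I\subset I_0$. All the classes $[M_I]$ with $I\subset I_0$ therefore lie in the free abelian group on $\mathcal S$, which has fewer than $2^{\aleph_0}$ elements. But by Lemma 5.2 there are $2^{\aleph_0}$ distinct such classes. This contradiction proves the claim.

As a subgroup of a free abelian group, $V$ is free, and its rank is $2^{\aleph_0}$. Let $W\subset\Xi$ be the image of a splitting of $\Xi\to V$. Assertion 1 of Theorem B is Lemma 5.1, and assertion 2 holds by construction.

For assertion 3, note that $\operatorname{div}(p)=0$. So if $\xi\in W$ is represented by a matrix over $\Lambda(G)[1/p]$, then $\operatorname{div}\xi$ is the class of a module. All the $M_I$ have the same rank, so every element of $V$ has rank $0$. Hence this module has rank $0$, so $\operatorname{div}\xi=0$ and $\xi=1$. ∎

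**Example.** Let $G=J$ be the false Tate group or the Heisenberg group above, with $H=A$. Each $M_I$ has rank one over $\Lambda(A)$, so it is simple in $\overline{\mathfrak M}$. By Lemma 5.2, the element
$$\frac{(1-u_{\rm even}\gamma)(1-u_{\rm odd}\gamma)}{(1-u_{\rm even}u_{\rm odd}\gamma)(1-\gamma)}$$
has nonzero boundary, although its value at every continuous representation is $1$.
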